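\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.5cm,vmargin=2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\E{\mathbf{E}}
\def\P{\mathbf{P}}
\def\R{\mathbf{R}}
\def\Ind{\mathbf{1}}
\def\F{\mathcal{F}}
\def\M{\mathcal{M}}
\def\ep{\varepsilon}
\def\D{\mathsf{D}}
\def\dd{\mathrm{d}}
\def\uR{\underline{R}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\out}{out}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Universal fluctuations and the diffusion constant\\ of branching random walks with selection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A population of $N$ particles on the line reproduces in discrete generations, and only the $N$ highest children survive. Brunet, Derrida, Mueller and Munier predicted that the fluctuations of such a front have a universal form. Maillard confirmed this for branching Brownian motion, started from a prepared configuration and observed for a time of order $\log^3N$. We prove it for general light-tailed reproduction laws with a density, from every initial configuration: each quantile of the population, centred explicitly, converges on the time scale $\log^3N$ to the predicted L\'evy process. We also let time tend to infinity first. The diffusion constant of the front is asymptotic to $\pi^4\sigma^2/(3\log^3N)$, and the speed is determined up to $o(\log^{-3}N)$, with a constant given by ladder heights and the derivative martingale.
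\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Definition of the model and statement of the main results}

A \emph{reproduction law} is the law of a finite or infinite random sequence $\xi_1\ge\xi_2\ge\cdots$ with at least two terms. In each generation of the $N$-particle branching random walk ($N$-BRW), a particle at $x$ is replaced by children at $x+\xi_1,x+\xi_2,\ldots$, independently for different particles. The $N$ highest children are then retained. Their positions in generation $n$ are $X_n(1)\ge\dots\ge X_n(N)$. We make three assumptions.
\begin{itemize}
\item[(H1)] $\E\sum_i e^{\xi_i}=1$ and $\E\sum_i\xi_ie^{\xi_i}=0$.
\item[(H2)] For some $\delta\in(0,1/2]$ we have $\E e^{-\delta\xi_2}<\infty$, and $\E(\sum_ie^{\theta\xi_i})^2<\infty$ whenever $|2\theta-1|\le\delta$.
\item[(H3)] The probability measure $\E\sum_ie^{\xi_i}\delta_{\xi_i}$ has a bounded density $q$.
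\end{itemize}
The first is a choice of coordinates. Put $\psi(\theta)=\log\E\sum_ie^{\theta\xi_i}$. If $\theta_*\psi'(\theta_*)=\psi(\theta_*)$ for some $\theta_*>0$, then the displacements $\theta_*\xi_i-\psi(\theta_*)$ satisfy (H1). After this change, the assumptions cover both types of generic model in \cite{BDMM07}. Examples are $k\ge2$ children with independent uniform or Gaussian displacements, and a Poisson process of children with intensity $|x|^k\Ind_{(x<0)}$, $k\ge0$.

Let $S$ be the centred random walk with step density $q$ and let $\sigma^2$ be the variance of a step. Let $\mathsf H_+$ and $\mathsf H_-$ be the first strict ascending ladder heights of $S$ and $-S$. For $y\ge0$, let $H(y)$ be the expected position of $S$ when it first exceeds $y$. Set
\[
I=\int_0^\infty e^{-y}H(y)\,\dd y=\frac{\E\mathsf H_+}{1-\E e^{-\mathsf H_+}},
\]
and for $\alpha\in(0,1]$ define $x_\alpha\ge0$ by $\int_{x_\alpha}^\infty e^{-y}H(y)\,\dd y=\alpha I$.

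Without selection, and starting from one particle at $0$, the derivative martingale $-\sum_{|v|=n}X(v)e^{X(v)}$ converges almost surely to a limit $\D\ge0$. By \cite[Theorem 2.2]{BIM}, there is a constant $c_\D$ such that
\begin{equation}\label{eq:BIM}
\E[\D\Ind_{(\D\le x)}]=\log x+c_\D+o(1)\quad\text{and}\quad x\P(\D>x)\to1,\qquad x\to\infty.
\end{equation}
That theorem requires non-arithmetic displacements and logarithmic moments of $\sum_ie^{\xi_i}$ and $\sum_i\xi_i^-e^{\xi_i}$. Here (H3) gives the former, and (H2) gives both sums a moment of order $1+\delta$. Write $L=\log N$ and define
\begin{equation}\label{eq:mu}
\mu_N=-\frac{\pi^2\sigma^2}{2(L+3\log L+c_*)^2},\qquad
c_*=c_\D+1+\frac{\E\mathsf H_-^2}{2\E\mathsf H_-}-\log(2\pi^2I).
\end{equation}

\begin{theorem}\label{th:levy}
Assume (H1)--(H3). Let the initial configurations be arbitrary, and fix $t_0>0$ and $\alpha\in(0,1]$. As $N\to\infty$, the process
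\[
\Big(X_{\lfloor(t_0+t)L^3\rfloor}(\lceil\alpha N\rceil)-X_{\lfloor t_0L^3\rfloor}(N)-\mu_NtL^3\Big)_{t\ge0}
\]
converges in finite-dimensional distributions to $(x_\alpha+\mathcal L_t)_{t\ge0}$, where $\mathcal L$ is the centred L\'evy process with
\[
\log\E e^{i\theta\mathcal L_1}=\kappa(\theta):=\pi^2\sigma^2\int_0^\infty\big((1+y)^{i\theta}-1-i\theta\log(1+y)\big)\frac{\dd y}{y^2}.
\]
\end{theorem}

The $k$-th cumulant of $\mathcal L_1$ is $\pi^2\sigma^2k!\sum_{j\ge1}j^{-k}$ for $k\ge2$, as predicted in \cite{BDMM06}. The second theorem takes the two limits in the opposite order.

\begin{theorem}\label{th:long}
Assume (H1)--(H3). For large $N$, the limits
\[
v_N=\lim_{n\to\infty}\frac{\E X_n(i)}n,\qquad D_N=\lim_{n\to\infty}\frac{\Var X_n(i)}n
\]
exist and depend neither on $i$ nor on the deterministic initial configuration. As $N\to\infty$,
\[
D_N=\frac{\pi^4\sigma^2+o(1)}{3\log^3N},\qquad v_N=\mu_N+o\Big(\frac1{\log^3N}\Big).
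\]
\end{theorem}

In the original coordinates $\sigma^2=\theta_*^2\psi''(\theta_*)$, and the diffusion constant is asymptotic to $\pi^4\psi''(\theta_*)/(3\log^3N)$.

\subsection{Motivation and related work}

The $N$-BRW is a basic microscopic model of a noisy Fisher--KPP front. Brunet and Derrida \cite{BD} explained the slowdown of order $L^{-2}$ in such fronts by a deterministic cutoff. With Mueller and Munier \cite{BDMM06,BDMM07}, they attributed the next correction and all fluctuations to rare particles that run far ahead. Their central claim is that the resulting statistics do not depend on the model.

The correction of order $L^{-2}$ was proved for the $N$-BRW by B\'erard and Gou\'er\'e \cite{BG}, and for general reproduction laws by Mallein \cite{Mal}. Mueller, Mytnik and Quastel \cite{MMQ} proved it for the stochastic Fisher--KPP equation. Durrett and Remenik \cite{DR} obtained a hydrodynamic limit for a related system and studied its travelling waves by Wiener--Hopf methods. Berestycki and Tough \cite{BT} identified the stationary profile of the Brownian system. With polynomial tails, the front behaves quite differently \cite{BM}.

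The closest earlier work is Maillard's theorem \cite{Ma}, which builds on the study of branching Brownian motion with absorption in \cite{BBS}. It gives the L\'evy limit for $N$-particle branching Brownian motion started from independent particles with a sine-exponential density. Transferring near-critical results of this kind to branching random walks is the first problem in \cite{Ma18}.

\subsection{Comparison with previous results and discussion}

The discussion in \cite{Ma} points out two restrictions: the special initial condition, and the possibility of a different speed or larger fluctuations beyond the time scale $L^3$. Theorems \ref{th:levy} and \ref{th:long} have neither restriction, and they hold for a whole class of reproduction laws. That law enters the limit only through $\sigma^2$ and the constants $c_*$ and $x_\alpha$.

The constant can be checked against the Brownian case. There is then no overshoot, and \eqref{eq:mu} formally becomes $c_*=c_\D+1-\log(2\pi^2)$. This is $\pi^{-2}$ times the mean at time $1$ of the L\'evy process in \cite[Theorem 1.1]{Ma}.

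We do not treat displacements without a density. Cumulants of order three and higher are identified for the limit process only, and not in the regime of Theorem \ref{th:long}.

\subsection{Overview of the proof}

Several ingredients are borrowed. The sine weight, and the role of the $1/x$ tail of $\D$, come from \cite{BBS}. Comparison with absorbing barriers and separate treatment of \emph{breakouts} are central in \cite{Ma}. The monotone coupling is that of \cite{BG}. We combine them with three further arguments.

First, the number of particles above $x$ satisfies a recursion of the form ``convolve, add noise, take the minimum with $N$'' (see \cite{BDMM07}). After an exponential tilt this recursion is a contraction, and it turns an $L^1$ estimate on the profile into a pointwise one. This locates the lowest particle up to a negative power of $L$. No special selection mechanism has to be constructed.

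Second, we work with steps of length slightly less than $L^2$, during which the two ends of the front do not interact. The lower end acts as a fixed barrier and the upper end produces the jumps. The mean increment depends on the configuration only through a relative error $L^{-c}$.

Third, any two configurations become ordered, up to a shift $O(\log L)$, after $L^2$ generations. Restarting the process therefore costs $O(\log L)$. The estimates of the second argument hold long enough to absorb this cost, which gives access to infinite times.

\subsection{Organisation of the article}

Section \ref{sec:main} states four propositions and deduces the theorems from them. The propositions are proved in Sections \ref{sec:rough} to \ref{sec:step}. The appendix contains the random walk estimates (S1)--(S3) and a variance bound.

\subsection{Notation guide}

We use the following abbreviations:
\[
\ell=\log L,\quad \gamma=\frac{\pi^2\sigma^2}2,\quad \eta=\frac1{50},\quad m=\lfloor L^{2-\eta}\rfloor,\quad m_1=\lfloor L^{2-2\eta}\rfloor,\quad \ep=\frac m{L^3},
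\]
\[
h(x)=\sin(-\pi x/L)\Ind_{[-L,0]}(x),\qquad \nu=\frac\pi{2L}h,\qquad s=-L-2\ell+\log(\pi^2I/2).
\]
Thus $\nu$ is a probability density. We write $\|\cdot\|$ for the $L^1(\R)$ norm, $\ip fg=\int fg$, and $\|\cdot\|_r$ for $L^r$ norms of random variables. The natural filtration is $(\F_n)$.

The letter $B$ denotes one large constant, subject to finitely many lower bounds that appear below. Positive constants $c,C$ may change from line to line, and $N$ is always large. An event is \emph{overwhelming} if its probability is at least $1-CL^{-100}$. All estimates are uniform over the stated class of initial configurations.

\section{The position of the front}\label{sec:main}

\subsection{Definitions}

The \emph{weight} of a particle at $x$ is $e^x$. Put
\[
W_n=\sum_ie^{X_n(i)},\qquad \zeta_n=\log W_n,\qquad \rho_n(y)=\sum_ie^{X_n(i)}q(y-X_n(i)).
\]
So $\rho_n$ is the mean weight density of the next generation before selection. Its centred version is the probability density $\bar\rho_n=W_n^{-1}\rho_n(\cdot+\zeta_n)$. We measure the position of the front by
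\[
\Phi_n=\zeta_n+\log Z_n=\log\ip{\rho_n}{h(\cdot-\zeta_n)},\qquad\text{where }Z_n=\ip{\bar\rho_n}h .
\]
Time $n$, or the configuration at that time, is \emph{good} if $Z_n\ge L^{-1/10}$. It is \emph{relaxed} if $\|\bar\rho_n-\nu\|\le L^{-1/5}$. At a relaxed time $Z_n=\pi/4+O(L^{-1/5})$.

A \emph{step} runs from a multiple $k$ of $m$ to $k+m$. Define $\Delta_k=\Phi_{k+m}-\Phi_k+\gamma m/L^2$ if this quantity is finite and at most $\ell^2$ in absolute value, and $\Delta_k=0$ otherwise. Finally, let $T=m\lceil t_*L^2/m\rceil$, where the constant $t_*\ge1$ is chosen in \eqref{eq:spectral}.

\subsection{A monotone coupling}

Order configurations by comparing their $i$-th highest particles for every $i$, with missing particles placed at $-\infty$. Let the $i$-th highest particles of two systems use the same copy of $(\xi_j)$ in each generation. Then the order is preserved, and the evolution commutes with translations \cite{BG}. In the same way the $N$-BRW dominates any system in which further particles are removed.

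Since $ie^{X_n(i)}\le W_n$, the quantity
\[
\Gamma_n=\max_{i\le N}\big(\zeta_n-\log i-X_n(i)\big)
\]
is nonnegative. Let $X^*$ be the process started from $X_0^*(i)=-\log i$. Then $X_0^*+\zeta_0-\Gamma_0\le X_0\le X_0^*+\zeta_0$, so under the coupling
\begin{equation}\label{eq:couple}
\zeta^*_n-\Gamma_0\le\zeta_n-\zeta_0\le\zeta^*_n\qquad\text{for all }n.
\end{equation}

\subsection{Results}

\begin{proposition}\label{pr:reg}
For every initial configuration and $L^2\le n\le\ell L^2$, we have $|\zeta_n-\zeta_0|+\Gamma_n\le C\ell$ with overwhelming probability. The $L^r$ norm of the left side is at most $C_rL^4$ for every $r$.
\end{proposition}

\begin{proposition}\label{pr:relax}
There is an integer constant $j_0$ with the following property. Put $n_0=j_0T$. For every initial configuration there are decreasing events $G_n\in\F_n$, indexed by the multiples of $m$ in $[n_0,\ell^4L^3]$, such that $n$ is good on $G_n$ and $\P(G_n^c)\le L^{-1/20}$. Moreover,
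\[
\P(G_n,\ n\text{ is not relaxed})\le CL^{-1/5}\qquad\text{for }n\ge n_0+\ell^2T.
\]
\end{proposition}

\begin{proposition}\label{pr:pin}
Fix $\alpha\in(0,1]$. If time $0$ is relaxed, then with overwhelming probability
\[
\big|X_k(\lceil\alpha N\rceil)-\zeta_0-s-x_\alpha\big|\le L^{-\eta/2}\qquad\text{for all }m_1\le k\le2m.
\]
\end{proposition}

\begin{proposition}\label{pr:step}
(a) If time $0$ is good, then $\E|\Delta_0|\le L^{3/20}\ep$, and $\Delta_0=\Phi_m-\Phi_0+\gamma m/L^2$ with overwhelming probability.

(b) There are numbers $d_N=2\gamma(3\ell+c_*+o(1))$ such that, whenever time $0$ is relaxed,
\[
\E\Delta_0=\ep\big(d_N+O(L^{-c})\big).
\]
Moreover, for each $\chi\in C^2(\R)$ with $\chi(0)=\chi'(0)=0$ and $\chi''$ bounded,
\[
\E\chi(\Delta_0)=\ep\Big(2\gamma\int_0^\infty\chi(\log(1+y))\frac{\dd y}{y^2}+o(1)\Big).
\]
\end{proposition}

\subsection{Proof of Theorem \ref{th:levy} assuming these results}

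Put $\bar v=-\gamma/L^2+d_N/L^3$, so that $\bar v=\mu_N+o(L^{-3})$. For multiples $n\ge n_0$ of $m$, define the martingale
\[
\M_n=\sum_{n_0\le k<n,\ m\mid k}\Ind_{(k\text{ relaxed})}\big(\Delta_k-\E[\Delta_k\mid\F_k]\big).
\]

\begin{lemma}\label{le:mart}
From every initial configuration, with probability at least $1-L^{-c}$,
\[
\big|\Phi_n-\Phi_{n_0}-(n-n_0)\bar v-\M_n\big|\le L^{-c}
\]
for all multiples $n$ of $m$ in $[n_0,\ell^4L^3]$.
\end{lemma}

\begin{proof}
With probability $1-O(L^{-1/20})$, all these times are good and no truncation occurs in the $\Delta_k$. By Proposition \ref{pr:step}(b), the relaxed steps then contribute $O(\ell^4L^{-c})$ to the left side. The other steps contribute at most
\[
\sum_k\Ind_{G_k}\Ind_{(k\text{ not relaxed})}(|\Delta_k|+C\ell\ep).
\]
By Propositions \ref{pr:relax} and \ref{pr:step}(a), the mean of this sum is at most $CL^{3/20}(\ell^2T/L^3+\ell^4L^{-1/5})$. Markov's inequality completes the proof.
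\end{proof}

Apply Proposition \ref{pr:step}(b) to the real and imaginary parts of $e^{i\theta x}-1-i\theta x$. Since $\E[\Delta_k\mid\F_k]=O(\ell\ep)$ at relaxed times,
\[
\E\big[e^{i\theta(\M_{k+m}-\M_k)}\mid\F_k\big]=1+\Ind_{(k\text{ relaxed})}\,\ep\,(\kappa(\theta)+o(1)).
\]
By Proposition \ref{pr:relax}, each step after time $n_0+\ell^2T$ starts at a relaxed time with probability $1-o(1)$. Successive conditioning therefore shows that $\M$, on the time scale $L^3$, converges in finite-dimensional distributions to $\mathcal L$.

For a generation $n$ of order $L^3$, let $n'$ be the multiple of $m$ in $(n-2m,n-m]$. It is relaxed with probability $1-o(1)$. By Proposition \ref{pr:pin}, in probability,
\[
X_n(\lceil\alpha N\rceil)=\Phi_{n'}-\log(\pi/4)+s+x_\alpha+o(1).
\]
As $x_1=0$ and $m\bar v\to0$, the theorem follows from Lemma \ref{le:mart}.\qed

\subsection{Proof of Theorem \ref{th:long} assuming these results}

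\paragraph{Reduction to a finite time.}
Start from $X_0^*$. Proposition \ref{pr:reg}, applied to the last $\lceil L^2\rceil$ generations, gives $\|\Gamma_n\|_2\le C\ell$ for $n\ge L^2$. The same bound holds for $n=0$.

Fix $n\ge L^2$ and $k\ge1$. Let $Y_j$ be the copy of $\zeta_n^*$ driven by the noise of generations $(j-1)n+1,\ldots,jn$. It is independent of $\F_{(j-1)n}$. By \eqref{eq:couple},
\[
\zeta^*_{jn}-\zeta^*_{(j-1)n}=Y_j+O(\Gamma_{(j-1)n}),\qquad
\E[\zeta^*_{kn}\mid\F_{jn}]=\zeta^*_{jn}+\E\zeta^*_{(k-j)n}+O(\Gamma_{jn}).
\]
Hence the $j$-th increment of the martingale $(\E[\zeta^*_{kn}\mid\F_{jn}])_j$ is within $C\ell$ of $Y_j-\E Y_j$ in $L^2$. These increments are orthogonal, so
\[
\Big|\frac{\E\zeta^*_{kn}}{kn}-\frac{\E\zeta^*_n}n\Big|\le\frac{C\ell}n,\qquad
\Big|\Big(\frac{\Var\zeta^*_{kn}}{kn}\Big)^{1/2}-\Big(\frac{\Var\zeta^*_n}n\Big)^{1/2}\Big|\le\frac{C\ell}{\sqrt n}.
\]
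Comparing $n$ and $n'$ with $nn'$ shows that both sequences are Cauchy. Their limits $v_N$ and $\sqrt{D_N}$ satisfy
\begin{equation}\label{eq:finite}
\big|nv_N-\E\zeta^*_n\big|\le C\ell,\qquad\big|(nD_N)^{1/2}-(\Var\zeta^*_n)^{1/2}\big|\le C\ell .
\end{equation}
We have $|X_n(i)-\zeta_n|\le L+\Gamma_n$. Together with \eqref{eq:couple}, this gives the same limits for every $i$ and every deterministic initial configuration.

\paragraph{Moments at a finite time.}
Let $n=JT$ with $J=\lfloor\ell^3L^3/T\rfloor$. Proposition \ref{pr:step}(b) with $\chi(x)=x^2$, and the identity $\int_0^\infty\log^2(1+y)y^{-2}\dd y=\pi^2/3$, give
\begin{equation}\label{eq:varM}
\E\M_n^2=\big(\pi^4\sigma^2/3+o(1)\big)\ell^3 .
\end{equation}
The increments of $\M$ are bounded by $2\ell^2$ and have conditional variance $O(\ep)$. Rosenthal's inequality gives $\|\M_n\|_4\le C\ell^2$.

At good times $|\zeta-\Phi|\le\ell$, and the first $j_0$ periods of length $T$ are controlled by Proposition \ref{pr:reg}. So, by Lemma \ref{le:mart}, with probability $1-O(L^{-c})$,
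\begin{equation}\label{eq:approx}
\zeta_{jT}-\zeta_0-jT\bar v=\M_{jT}+O(\ell)\qquad(0\le j\le J),
\end{equation}
where $\M=0$ before time $n_0$. Let $\Xi$ be the largest absolute value of the left side. By Doob's inequality, $\P(\Xi>\ell^2)\le1/2$ from \emph{every} initial configuration.

Restart at each multiple of $T$ at which the deviation since the last restart exceeds $\ell^2$. The number $\mathcal N$ of restarts up to time $n$ satisfies $\P(\mathcal N\ge k)\le2^{-k}$, and
\[
\Xi\le(\mathcal N+1)\Big(\ell^2+C+\max_{j<J}|\zeta_{(j+1)T}-\zeta_{jT}|\Big).
\]
By Proposition \ref{pr:reg} the maximum has $L^8$ norm $O(\ell)$. Hence $\|\Xi\|_4\le C\ell^2$.

By the Cauchy--Schwarz inequality, the exceptional event in \eqref{eq:approx} is now negligible, and $\|\zeta_n-\zeta_0-n\bar v-\M_n\|_2\le C\ell$. Insert this and \eqref{eq:varM} into \eqref{eq:finite}, using $\zeta_0^*=O(\ell)$. We obtain
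\[
v_N=\bar v+O(\ell^{-2}L^{-3}),\qquad (nD_N)^{1/2}=\big((\pi^4\sigma^2/3+o(1))\ell^3\big)^{1/2}+O(\ell).
\]
Since $n\sim\ell^3L^3$, the theorem is proved.\qed

\section{Relaxation of the profile}\label{sec:rough}

From now on we translate the initial configuration so that $\zeta_0=0$. We embed the $N$-BRW in the \emph{free} branching random walk, without selection, which has the same initial particles. The total weight of the free system is a martingale.

For a horizon $n$ and an interval $J$, let $R_J=\sum_ve^{X(v)}q(\cdot-X(v))$. The sum is over the free particles of generation $n$ whose ancestral line lies in $J$ at times $1,\ldots,n$. The many-to-one formula says that $\E R_J=\rho_0Q^J_n$, where
\[
Q_n^J(x,\dd y)=\P_x(S_0,\ldots,S_{n-1}\in J,\ S_n\in\dd y).
\]
Let $K_n$ be the kernel at time $n$ of Brownian motion with variance $\sigma^2$, killed outside $[-L,0]$. With $\lambda_n=e^{-\gamma n/L^2}$ we have $K_nh=\lambda_nh$ and $\nu K_n=\lambda_n\nu$. By the sine expansion of $K_n$, we can choose $t_*$ so that for $n\ge T$ and $f\in L^1$,
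\begin{equation}\label{eq:spectral}
K_n1\le Ch,\qquad \big\|fK_n-\tfrac4\pi\lambda_n\ip fh\nu\big\|\le\tfrac14\lambda_n\|f\|.
\end{equation}

\subsection{Comparison with fixed barriers}

\begin{lemma}\label{le:rough}
Start from at most $N$ particles, let $m\le n\le\ell L^2$, and put $\uR=R_{[-L+B\ell,-B\ell]}$. There are a variable $\vartheta\ge0$ with $\E\vartheta\le C\ell/\sqrt n$ and an overwhelming event $\Omega$ on which the following hold.
\begin{itemize}
\item[(i)] Up to time $n$ the free system has weight at most $L^B$, and selection removes no particle at or above $-L+B\ell$. The particles of the $N$-BRW at time $n$ whose line has been below $-L-B\ell$ at a positive time have weight at most $L^{-10}$.
\item[(ii)] We have $\uR\le\rho_n$, $\ \|\rho_n-\uR\|\le C\ell/\sqrt n+\vartheta$, and $\|\uR-\E\uR\|\le L^{-B/10}$.
\end{itemize}
In particular $\|\uR-\rho_0K_n\|\le CL^{-1/2}$ on $\Omega$, by Lemma \ref{le:kernel}.
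\end{lemma}

\begin{proof}
The bound $L^B$ fails with probability at most $L^{-B}$, by the maximal inequality. If a particle at $x$ is removed, then $N$ others are at least as high, so $Ne^x<L^B$. The retained particles of one generation which lie below $-L-B\ell$ have weight at most $L^{-B}$. Their descendants at time $n$, summed over the generations, have mean weight at most $nL^{-B}$. This proves (i) and $\uR\le\rho_n$.

Let $\vartheta$ be the weight at time $n$ of the free particles whose running maximum lies in $(-B\ell,B\ell]$. Its mean is bounded by Lemma \ref{le:kernel}(a). With $R'=R_{[-L-B\ell,-B\ell]}$, part (i) gives
\[
\|\rho_n-\uR\|\le\|R'\|-\|\uR\|+\vartheta+L^{-10}.
\]
Also $\E\|R'\|-\E\|\uR\|\le C\ell/\sqrt n$, again by Lemma \ref{le:kernel}(a).

In each of $\uR(y)$ and $\|R'\|$, a particle born at $x$ contributes on average at most
\[
Ce^x\Ind_{(x\le-B\ell)}\le CL^{-B/4}e^{(1+\delta)x/2}.
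\]
By Lemma \ref{le:var}, these variables have variance at most $CnL^{-B/2}$. Integrate the standard deviation of $\uR(y)$ over $|y|\le2L$. Outside this range $\E\uR$ has exponentially small mass. Thus $\E\|\uR-\E\uR\|\le CL^{3-B/4}$, and the Markov and Chebyshev inequalities give (ii).
\end{proof}

\subsection{Proof of Proposition \ref{pr:reg}}

By Lemma \ref{le:rough}, $\zeta_n\le B\ell$ with overwhelming probability. So the first assertion follows if we show, with overwhelming probability,
\begin{equation}\label{eq:profile}
X_n(i)\ge-\log i-C\ell\qquad(i\le N).
\end{equation}
We do this in three stages, using monotonicity between them.

\emph{Stage 1.} Since $1=W_0\le(1+L)\max_iie^{X_0(i)}$, some $i$ has $X_0(i)\ge-\log i-C\ell$. If $i>NL^{-3B}$, keep only $\lfloor NL^{-3B}\rfloor$ of the highest particles. If $i<L^{3B}$, then $X_0(1)\ge-C\ell$. In that case follow the top particle for $r=\lceil5B\ell\rceil$ generations, keeping only the two highest children of each particle. By (H2) and a first moment bound, all $2^r\ge L^{3B}$ descendants lie above $X_0(1)-Cr$ with probability at least $1-e^{-r}$.

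In every case, after $O(\ell)$ generations the system dominates $k$ particles placed at one point, with $L^{3B}\le k\le NL^{-3B}$ and total weight at least $L^{-C}$.

\emph{Stage 2.} After a translation by $O(\ell)$, consider $k$ particles at $-\log k$. Run them for a time $n'=n-O(\ell)$. Let $z\in[-L+3B\ell,-3B\ell]$.

A Brownian motion started within distance $O(1)$ of $-\log k$ stays in $[-L+2B\ell,-2B\ell]$ and ends in $[z,z+1]$ with probability at least $cL^{-3-2\gamma}$. This follows from the usual lower bound on the killed kernel by its first eigenfunction. The exponent does not depend on $B$. Hence, for $B$ large, (S2) and Lemma \ref{le:rough}(ii) show that on $\Omega$, for all such $z$,
\[
\int_{|y-z|\le2B\ell}\rho_{n'}(y)\,\dd y\ge L^{-4-2\gamma}.
\]
Since $W_{n'}\le L^B$ and $S_1$ has exponential tails, at least half of this lower bound comes from particles within $C\ell$ of $z$. There are thus at least $e^{-z}L^{-C'}$ particles above $z-C\ell$. This proves \eqref{eq:profile} at the end of this stage for $i\le NL^{-C''}$.

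\emph{Stage 3.} Choose a constant $r_0$ with $\P(\xi_2\ge-r_0)\ge9/10$. If $i$ particles lie above $x$, then with probability at least $1-e^{-ci}$ there are $\min(N,3i/2)$ particles above $x-r_0$ in the next generation. Apply this for $O(\ell)$ generations to each power of two $i$ in $[L,NL^{-C''}]$. This extends \eqref{eq:profile} to all ranks, with a larger constant. The length of Stage 2 is chosen so that the total is $n$.

For the moment bound, note that $\zeta_n$ has an exponential upper tail and that $X_0(1)\ge-L$. The number of particles above a given level doubles in each generation, until it reaches $N$, provided the level is lowered by the largest of the $N$ variables $\xi_2^-$ of that generation. This largest variable has $L^r$ norm at most $C_rL$. Hence $\|X_n(N)^-\|_r\le C_rnL$, which suffices.\qed

\subsection{Proof of Proposition \ref{pr:relax}}

Let $T\le n\le2T$, so that $\lambda_n$ is bounded below. By Lemma \ref{le:rough} and \eqref{eq:spectral}, on $\Omega$,
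\begin{equation}\label{eq:Wn}
W_n\le CZ_0+CL^{-1/2}+\vartheta .
\end{equation}

\paragraph{Reaching a good time.}
If time $0$ is not good, \eqref{eq:Wn} gives $\E[W_T\Ind_\Omega]\le CL^{-1/10}$. Let $\mathsf t$ be the first good multiple of $T$. Iterating, $W_{j_0T}$ has mean at most $(CL^{-1/10})^{j_0}$ on the intersection of $\{\mathsf t\ge j_0T\}$ with the $j_0$ events $\Omega$.

On the other hand, Proposition \ref{pr:reg} gives $W_{j_0T}\ge L^{-C'}$ with overwhelming probability, where $C'$ does not depend on $j_0$. So for $j_0\ge10(C'+2)$ we have $\mathsf t\le n_0-T$ with probability $1-O(1/L)$.

\paragraph{Evolution from a good time.}
Now let time $0$ be good. On $\Omega$ we have $W_n\ge\ip{\uR}h\ge cZ_0$, so $|\zeta_n|\le B\ell$. Translating $h$ by $\zeta_n$ changes it by $O(\ell/L)$ uniformly, and translating $\nu$ changes it by $O(\ell/L)$ in $L^1$. Therefore
\begin{equation}\label{eq:Zn}
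-CL^{-1/2}\le e^{\Phi_n}-\lambda_nZ_0\le CL^{-1/2}+\vartheta .
\end{equation}
Put $e_n=\|\bar\rho_n/Z_n-\frac4\pi\nu\|$. Apply \eqref{eq:spectral} to $f=\rho_0-\frac4\pi Z_0\nu$, which satisfies $\ip fh=0$. With \eqref{eq:Wn}, \eqref{eq:Zn} and $Z_n=e^{\Phi_n}/W_n$, we get on $\Omega$
\begin{equation}\label{eq:rec}
\frac1{Z_n}\le C+\frac{C\vartheta}{Z_0},\qquad e_n\le\frac{e_0}2+CL^{1/10}(L^{-1/2}+\vartheta).
\end{equation}
Since $\E\vartheta\le C\ell/L$, the first inequality yields
\begin{equation}\label{eq:exit}
\E[Z_n^{-1}\Ind_\Omega]\le C,\qquad\P(\Omega,\ n\text{ is not good})\le C\ell L^{-11/10}/Z_0 .
\end{equation}

\paragraph{Conclusion.}
Let $G_n$ be the event that $\mathsf t\le n_0-T$ and all multiples of $m$ in $[\mathsf t+T,n]$ are good. Each of these times lies on one of the $O(L^\eta)$ chains
\[
\mathsf t,\quad\mathsf t+r,\quad\mathsf t+r+T,\quad\mathsf t+r+2T,\ \ldots\qquad(T\le r<2T,\ m\mid r).
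\]
Stop a chain when a time is not good or an event $\Omega$ fails. By \eqref{eq:exit}, it stops at the first link with probability $O(\ell/L)$, and at any given later link with probability $O(\ell L^{-11/10})$. A chain has $O(\ell^4L)$ links. Thus $\P(G_n^c)\le C\ell^5L^{\eta-1/10}\le L^{-1/20}$.

At a good time, $e_n\le CL^{1/10}$. By \eqref{eq:rec}, after $j$ links the mean of $e_n$ on the event that the chain has not stopped is at most $C2^{-j}L^{1/10}+CL^{-2/5}$. Since $\|\bar\rho_n-\nu\|\le2e_n$, Markov's inequality finishes the proof.\qed

\section{The lower end of the front}\label{sec:pin}

This section proves Proposition \ref{pr:pin}.

\subsection{The recursion and its stationary solution}

Let $u_k(x)$ be $e^x$ times the number of particles in $[x,\infty)$ at time $k$. Define $\tilde u_k$ in the same way from the children before selection. Then
\begin{equation}\label{eq:obstacle}
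u_k(x)=\min(Ne^x,\tilde u_k(x)),\qquad\tilde u_k=u_{k-1}*q+\omega_k,
\end{equation}
where $\omega_k(x)$ is centred given $\F_{k-1}$. With $\mathsf e(x)=e^x\Ind_{(x\le0)}$, we have $u_0*q=\rho_0*\mathsf e$.

A particle at $y$ has at most $e^{(y-x)/2}\sum_ie^{\xi_i/2}$ children in $[x,\infty)$. By (H2), the conditional variance of $\omega_k(x)$ is therefore at most $Ce^xW_{k-1}$. Also $\E\tilde u_k(x)\le\E W_{k-1}\le1$. Hence
\begin{equation}\label{eq:noise}
\E|\omega_k(x)|\le C\min(1,e^{x/2}).
\end{equation}

Extend $H$ by $0$ to the negative half-line. Conditioning on the first step of $S$ gives $H*q=H$ on $[0,\infty)$. On that half-line, $H>0$ and $y\le H(y)\le y+C$ by \eqref{eq:over}. Put
\[
F(x)=\frac1I\int_x^\infty e^{-y}H(y)\,\dd y,\qquad\tilde F(x)=\frac1I\int_x^\infty e^{-y}(H*q)(y)\,\dd y .
\]
These functions agree on $[0,\infty)$, and $\tilde F\ge1=F$ on $(-\infty,0]$. So $F=\min(1,\tilde F)$. Since $H*q$ is continuous, $\tilde F$ is continuously differentiable, with $\tilde F(x_\alpha)=\alpha$ and $\tilde F'(x_\alpha)<0$.

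The definition of $s$ means that $Ne^s/I=\pi^2/(2L^2)$. The function
\[
\phi(x)=Ne^xF(x-s)=\frac{\pi^2}{2L^2}(H*\mathsf e)(x-s)
\]
satisfies $(\phi*q)(x)=Ne^x\tilde F(x-s)$. Hence $\phi=\min(Ne^x,\phi*q)$, which is \eqref{eq:obstacle} without noise. Its slope at infinity equals the slope of $\nu$ at $-L$. Consequently
\begin{equation}\label{eq:init}
|u_0*q-\phi*q|(y)\le|(\rho_0-\nu)*\mathsf e|(y)+CL^{-2}\big(\ell+L^{-2}|y+L|^3\big),\qquad y\in\R.
\end{equation}

\subsection{Contraction}

Let $w_k=|\tilde u_k-\phi*q|$ and $s_0=-L-B\ell$. Then $|u_k-\phi|\le w_k$ everywhere. Moreover $|u_k-\phi|\le Ne^{s_0}=L^{-B}$ on $(-\infty,s_0]$. So
\[
w_{k+1}\le(w_k\Ind_{(s_0,\infty)})*q+L^{-B}+|\omega_{k+1}| .
\]
Iterating gives
\begin{equation}\label{eq:duhamel}
w_k(x)\le\E_0\big[|u_0*q-\phi*q|(x-S_{k-1})\,\Ind_{E}\big]+kL^{-B}+\sum_{j=1}^k|\omega_j|*q^{*(k-j)}(x),
\end{equation}
where $E=\{x-S_j>s_0\text{ for }1\le j<k\}$.

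Take $x=s+x_\alpha\pm L^{-\eta/2}$ and $m_1\le k\le2m$. By \eqref{eq:noise} and (S2), the mean of the last sum is smaller than any power of $1/L$. So with overwhelming probability it is at most $L^{-3}$ for all these $x$ and $k$.

By (S3), $\P(E)\le C\ell/\sqrt k$. Use (S3) for the first half of the path and (S1) for the second half. This shows that on $E$ the variable $S_{k-1}$ has a subprobability density bounded by $C\ell/k$. Also $|S_{k-1}|\le\ell\sqrt k$ outside an event of probability at most $2e^{-c\ell^2}$. Inserting \eqref{eq:init} into \eqref{eq:duhamel}, we obtain
\[
L^2w_k(x)\le C\Big(\frac{\ell L^{2-1/5}}k+\frac{\ell^2}{\sqrt k}+\frac{\ell^4k}{L^2}+\frac1L\Big)\le C\ell^4L^{-\eta}.
\]

As $Ne^x$ is of order $L^{-2}$, the number of children in $[x,\infty)$ is $N(\tilde F(x-s)+O(\ell^4L^{-\eta}))$. This number is less than $\alpha N$ for $x=s+x_\alpha+L^{-\eta/2}$, and greater than $\alpha N$ for $x=s+x_\alpha-L^{-\eta/2}$. The proposition follows.\qed

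\section{One step of the front}\label{sec:step}

This section proves Proposition \ref{pr:step}. The horizon is $n=m$. We write $\Delta=\Delta_0$ and $h_*=h(\cdot-\zeta_m)$.

\subsection{Good configurations}

On $\Omega$, Lemmas \ref{le:rough} and \ref{le:kernel}(b) give $\ip\uR h=\lambda_mZ_0+O(\ell/\sqrt m)$. In particular $|\zeta_m|\le B\ell$. Since $\|\uR\|\le2$ and $|h_*-h|\le C\ell/L$,
\[
-C\ell/\sqrt m\le\ip{\rho_m}{h_*}-\lambda_mZ_0\le C\ell/\sqrt m+\vartheta .
\]
Thus $|\Phi_m-\Phi_0|\le C\ell$ on $\Omega$, and
\[
\E|\Delta|\le CL^{1/10}\ell/\sqrt m\le C\ell L^{1/10+3\eta/2}\ep .
\]
This proves (a). \emph{For the rest of the section, time $0$ is relaxed.}

\subsection{Replacing selection by a barrier}

Intersect $\Omega$ with the event of Proposition \ref{pr:pin} for $\alpha=1$. On this event, compare the $N$-BRW with the free system killed below $s$. By Lemma \ref{le:rough}(i), apart from weight $L^{-10}$ they differ only through lines such that
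\begin{itemize}
\item the minimum before time $m_1$ is within $B\ell$ of $-L$, or
\item the minimum over $[m_1,m]$ is within $L^{-\eta/2}$ of $s$.
\end{itemize}
We bound the mean $h$-weight of these lines by the many-to-one formula, splitting $\rho_0=\nu+(\rho_0-\nu)$.

From any starting point, both events have probability $O(\ell/\sqrt{m_1})$, by Lemma \ref{le:kernel}(a) and (S1). The part $\rho_0-\nu$ therefore contributes at most $C\ell L^{2\eta-1/5}\ep$.

For the part $\nu$, condition on the increments of the walk. We may assume that it moves by at most $\ell\sqrt{m_1}$ up to time $m_1$ and by at most $\ell\sqrt m$ up to time $m$. The starting points that realise the two events then form intervals of $\nu$-mass at most $C\ell^2\sqrt{m_1}/L^2$ and $CL^{-\eta/2}\ell\sqrt m/L^2$. On both events $h(S_m)\le C\ell\sqrt m/L$. Altogether,
\begin{equation}\label{eq:barrier}
\E\big[\big|\ip{\rho_m}h-\ip{R_{[s,\infty)}}h\big|\Ind_\Omega\big]\le C\ell^3L^{-\eta/2}\ep .
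\end{equation}

Next we replace $h_*$ by $h$. On $\Omega$ we have $\|\rho_m-\nu\|\le CL^{-\eta}+\vartheta$ and $|\zeta_m|\le C\min(\ell,L^{-\eta}+\vartheta)$. Moreover,
\[
\ip\nu{h-h_*}=\frac\pi{4L}\int(h-h_*)^2\le C\zeta_m^2/L^2 .
\]
It follows that $|\ip{\rho_m}{h_*-h}|\le C(L^{-2\eta}+\ell\vartheta)/L$. This bound has mean $O(L^{-\eta}\ep)$.

Introduce a parameter $A\in[1,\ell/2]$ and the level $a=\ell-A$. Write
\[
\ip{R_{[s,\infty)}}h=U+V,\qquad U=\ip{R_{[s,a]}}h,\qquad\bar U=\E U,\qquad Y=\frac{U-\bar U+V}{\bar U}.
\]
By Lemma \ref{le:kernel}(b), $\bar U=\pi/4+O(L^{-\eta})$. On $\Omega$, both $\ip{\rho_m}h$ and $\ip{\rho_m}{h_*}$ are at least $\pi/4-o(1)$. Let $\Psi_0$ be a smooth function equal to $\log(1+y)$ for $y\ge-1/2$ and constant for $y\le-3/4$. The preceding estimates give
\begin{equation}\label{eq:decomp}
\Delta=\log\frac{\bar U}{\lambda_mZ_0}+\Psi_0(Y)+\mathcal E,\qquad\E|\mathcal E|\le L^{-\eta/3}\ep .
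\end{equation}
The complement of $\Omega$ is negligible here and below, because $\E|Y|\le C$ bounds all moments of $\Psi_0(Y)$. On $\Omega$ we have $|\Psi_0(Y)|\le C\ell$.

\subsection{The particles that stay below $a$}

Let $\tau$ be the first time $k\ge0$ with $S_k\notin[s,a]$. We first record two estimates on exits.

The density $\nu$ has slope $\pm\pi^2/(2L^2)$ at its endpoints. By (S2), $\E_0(\max_{j<k}S_j)^2=\sigma^2k(1+O(\ell/\sqrt k))$, and the same holds for the minimum. Integrate over the starting point. For $m/2\le k\le m$ and any level within $\sqrt L$ of $0$ or of $-L$, this gives
\begin{equation}\label{eq:flux}
\P_\nu(S\text{ is beyond that level at some time before }k)=\frac{\gamma k}{2L^2}\big(1+O(L^{-\eta/2})\big).
\end{equation}
Here ``beyond'' means on the side away from $-L/2$.

Under $\P_\nu$ or $\P_{\rho_0}$, the walk therefore leaves $[-L+B\ell,-B\ell]$ before time $m$ with probability $O(m/L^2)$. Apply (S3) from that moment on. For $\rho\in\{\nu,\rho_0\}$ we obtain
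\begin{equation}\label{eq:occ}
\P_\rho(\tau<m)+\E_\rho\sum_{k<\tau\wedge m}\big(e^{\delta(S_k-a)}+e^{\delta(s-S_k)}\big)\le Cm/L^2 .
\end{equation}
By \eqref{eq:over}, under $\P_\nu$ the overshoot at time $\tau$, conditioned on exit before time $m$ through either end, has a uniformly exponential tail.

\paragraph{The mean.}
Put $g=Q^{[s,a]}_mh$ and $\mathcal I_A=\frac4\pi\ip\nu{g-\lambda_mh}$. By Lemma \ref{le:kernel}(b),
\[
\bar U=\lambda_mZ_0+\tfrac\pi4\mathcal I_A+O(L^{-1/5}\ell/\sqrt m).
\]
To compute $\mathcal I_A$, let $\tilde h(x)=\sin(-\pi x/L)$ on all of $\R$, and let $\out(x)$ be the distance from $x$ to $[-L,0]$. We have $|h-\tilde h|\le\pi\out/L$. By (S1), replacing $h(S_m)$ by $\tilde h(S_m)$ in $g$ costs $O(\ell^2/(L\sqrt m))$.

The number $\varphi=\E_0e^{i\pi S_1/L}$ satisfies $\log\varphi=-\gamma/L^2+iO(L^{-3})+O(L^{-4})$, with real error terms. By the symmetry of $\nu$,
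\[
\E_\nu\tilde h(S_m)=\tfrac\pi4\operatorname{Re}\varphi^m=\tfrac\pi4\lambda_m+O(\ep/L).
\]
On $\{\tau<m\}$, the conditional mean of $\tilde h(S_m)$ at time $\tau$ is $\tilde h(S_\tau)(1+O(L^{-\eta}))+O(\ep)$. Also $\tilde h(S_\tau)=-\pi\out(S_\tau)/L+O(\out(S_\tau)^3/L^3)$. Subtracting these paths gives
\begin{equation}\label{eq:I}
\mathcal I_A=\frac4L\E_\nu[\out(S_\tau);\tau<m]+O(\ell L^{-\eta}\ep).
\end{equation}
In particular $\mathcal I_A=O(\ell\ep)$, and
\begin{equation}\label{eq:logU}
\log\frac{\bar U}{\lambda_mZ_0}=\mathcal I_A+O(\ell L^{-\eta}\ep).
\end{equation}

\paragraph{The variance.}
We use Lemma \ref{le:var}, with particles stopped on leaving $[s,a]$. The initial particles lie in $(-\infty,0]$. Those above $-B\ell$ have weight at most $C\int_{-B\ell}^\infty\rho_0\le CL^{-1/5}$. Together with \eqref{eq:occ} and the many-to-one formula, this shows that the sum in that lemma satisfies
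\begin{equation}\label{eq:active}
\E\sum_{v\text{ active}}e^{(1+\delta)X(v)}\le Ce^{\delta a}m/L^2 .
\end{equation}
Since $a\ge0$, we have $h(y)\le\pi(a-y)^+/L$. By \eqref{eq:harm}, a particle born at $x\le a$ contributes to $U$ on average at most
\[
Ce^x(1+a-x)/L\le CL^{-1}e^{(1-\delta)a/2}e^{(1+\delta)x/2}.
\]
Therefore
\begin{equation}\label{eq:varU}
\Var U\le Ce^{-A}\ep .
\end{equation}

\subsection{The breakouts}

A \emph{breakout} is a free particle $u$, in one of the generations $1,\ldots,m$, whose line leaves $[s,a]$ for the first time at $u$ and does so upwards. Then $V=\sum_uV_u$, where $V_u$ is the contribution of $u$ and its descendants. Given the breakouts, the $V_u$ are independent. Write $V_{r,x}$ for the contribution of a particle at $x>a$ with $r$ generations remaining. Put $\beta=e^x/L$ and $b(y)=\min(y,y^{1/4})$.

\begin{lemma}\label{le:family}
For $t\ge1$ we have $\P(V_{r,x}>\beta t)\le C(1+\log t)/t$. Consequently $\E b(V_{r,x})\le CA^2b(\beta)$. Moreover, $V_{r,x}/(\pi\beta)$ converges in law to $\D$ as $N\to\infty$, uniformly for $a<x\le\ell$ and $L\le r\le m$.
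\end{lemma}

\begin{proof}
Some descendant exceeds $x+\log t$ with probability at most $1/t$. By \eqref{eq:harm}, the lines that stay below this level contribute at most $C\beta(1+\log t)$ on average. This gives the tail bound. Integrating it, with $\beta\ge e^{-A}$, gives the bound on $\E b(V_{r,x})$.

Now let $\mathsf W_r=\sum_ve^{X(v)-x}$ and $\D_r=\sum_v(x-X(v))e^{X(v)-x}$, summed over the descendants after $r$ generations. With probability at least $1-1/L$, no descendant exceeds $x+\ell$. By (S3), the mean of $\mathsf W_r$ on that event is at most $C\ell/\sqrt r$. So $\ell\mathsf W_r\to0$ in probability.

By (S2), lines that move farther than $\ell\sqrt m$ contribute negligibly to $V_{r,x}/\beta$ and to $\D_r$. This includes the lines that reach $s$. At the endpoint $y$ of any other line staying below $x+\ell$,
\[
\E_yh(S_1)=\frac\pi L\big[(x-y)(1+O(\ell^2L^{-\eta}))+O(\ell)\big].
\]
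Hence $V_{r,x}/(\pi\beta)-\D_r\to0$ in probability, and $\D_r\to\D$.
\end{proof}

Let $\Psi$ be either $\Psi_0$ or $\chi\circ\Psi_0$. Then
\[
\Psi(0)=0,\qquad|\Psi'(y)|\le C(1+|y|)^{-3/4},\qquad|\Psi''(y)|\le C(1+|y|)^{-3/2}.
\]
We now reduce $\E\Psi(Y)$ to the contribution of a single breakout.

Put $\Sigma=\sum_ub(e^{X(u)}/L)$. By the many-to-one formula and \eqref{eq:occ}, $\E\Sigma\le C\ep$. A particle born at $x$ contributes to $\Sigma$ on average at most $b(e^x/L)\le(e^x/L)^{(1+\delta)/2}$. So Lemma \ref{le:var} and \eqref{eq:active} give
\begin{equation}\label{eq:Sigma}
\E\Sigma^2\le C\ep^2+Ce^{-\delta A}\ep .
\end{equation}
Also $\E(V\wedge1)\le CA^2\ep$, by Lemma \ref{le:family}.

Expand $\Psi(Y)$ around $V/\bar U$, and use that $U-\bar U$ is centred. With \eqref{eq:varU},
\[
\big|\E\Psi(Y)-\E\Psi(V/\bar U)\big|\le C\big(\E(V\wedge1)\Var U\big)^{1/2}+C\Var U\le CAe^{-A/2}\ep .
\]
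For $y,y'\ge0$, integrating $\Psi''$ twice gives $|\Psi(y+y')-\Psi(y)-\Psi(y')|\le Cb(y)b(y')$. The function $b$ is subadditive. By conditional independence of the $V_u$,
\[
\E\Big|\Psi(V/\bar U)-\sum_u\Psi(V_u/\bar U)\Big|\le C\,\E\sum_{u\ne u'}b(V_u)b(V_{u'})\le CA^4\E\Sigma^2 .
\]

Since $|y\Psi'(y)|\le Cb(y)$, replacing $\bar U$ by $\pi/4$ in the sum costs $O(A^2L^{-\eta}\ep)$ on average. Put $g_r(x)=\E\Psi(\frac4\pi V_{r,x})$ and
\[
\mathcal J_A(\Psi)=\E_\nu\big[e^{-S_\tau}g_{m-\tau-1}(S_\tau);\ \tau<m,\ S_\tau>a\big].
\]
By the many-to-one formula, $\E\sum_u\Psi(\frac4\pi V_u)$ is the same expression with $\rho_0$ in place of $\nu$. The integrand is $O(A^2/L)$, so the difference is $O(A^2L^{-6/5})$. Collecting the errors, we have uniformly in $A\in[1,\ell/2]$
\begin{equation}\label{eq:J}
\E\Psi(Y)=\mathcal J_A(\Psi)+O\big((e^{-\delta A/2}+L^{-\eta/2})\ep\big).
\end{equation}

\subsection{Proof of Proposition \ref{pr:step}(b)}

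Neither $\mathcal I_A$ nor $\mathcal J_A$ depends on the initial configuration. Define $\ep d_N=\mathcal I_{\ell/2}+\mathcal J_{\ell/2}(\Psi_0)$. Equations \eqref{eq:decomp}, \eqref{eq:logU} and \eqref{eq:J} with $A=\ell/2$ give
\[
\E\Delta=\ep\big(d_N+O(L^{-c})\big).
\]
It remains to identify the limits. Since $\Delta$ does not depend on $A$, we may do this with $A$ fixed. Write $o_A(1)$ for a term that vanishes when first $N$ and then $A$ tends to infinity.

\paragraph{The upper end.}
We have $\beta^{-1}\E\Psi(\beta\D)=\int_0^\infty\Psi'(\beta y)\P(\D>y)\,\dd y$. By \eqref{eq:BIM} and dominated convergence, as $\beta\to0$,
\begin{align}
\beta^{-1}\E\chi(\log(1+\beta\D))&\to\int_0^\infty\chi(\log(1+y))\frac{\dd y}{y^2},\label{eq:lim1}\\
\beta^{-1}\E\log(1+\beta\D)&=\log(1/\beta)+c_\D+1+o(1).\label{eq:lim2}
\end{align}
For \eqref{eq:lim2} we used $\int_0^x\P(\D>y)\,\dd y=\log x+c_\D+1+o(1)$ and $\int_0^\infty(\frac1{1+t}-\Ind_{(t\le1)})\frac{\dd t}t=0$.

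Let $\P^*$ be $\P_\nu$ conditioned on $\{\tau<m,\ S_\tau>a\}$, and let $z=S_\tau-a$. By (S2), visiting both ends before time $m$ has negligible probability. So \eqref{eq:flux} gives
\[
\mathcal J_A(\Psi)=2\gamma\ep\,(1+O(L^{-\eta/2}))\ \E^*\Big[\frac{g_{m-\tau-1}(S_\tau)}{4e^{z-A}}\Big].
\]
The last integrand is $O(A^2)$. The variable $z$ has a uniformly exponential tail, and $\P^*(m-\tau-1<L)\to0$ by \eqref{eq:flux}. So we may restrict to $z\le A/2$ and $m-\tau-1\ge L$, with an error $o_A(1)$. There Lemma \ref{le:family}, whose tail bound gives uniform integrability, allows us to replace $g_{m-\tau-1}(S_\tau)$ by $\E\Psi(4e^{z-A}\D)$. By \eqref{eq:lim1} and \eqref{eq:lim2},
\begin{align}
\mathcal J_A(\chi\circ\Psi_0)&=2\gamma\ep\Big(\int_0^\infty\chi(\log(1+y))\frac{\dd y}{y^2}+o_A(1)\Big),\label{eq:Jchi}\\
\mathcal J_A(\Psi_0)&=2\gamma\ep\big(A-\E^*z-\log4+c_\D+1+o_A(1)\big).\label{eq:Jlog}
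\end{align}

\paragraph{The lower end.}
By the renewal theorem \cite[Chapter XI]{Fe} and \eqref{eq:over}, the mean overshoot below a distant level converges to $\E\mathsf H_-^2/(2\E\mathsf H_-)$. The limit is the same under $\P_\nu$ conditioned on exit at the bottom before time $m$.

To see this, condition instead on passing below $s+\sqrt L/2$ before time $m$. By \eqref{eq:flux} this enlarges the event by a factor $1+o(1)$. The strong Markov property applies at that passage time, when the walk is still at distance at least $\sqrt L/4$ above $s$ with conditional probability $1-o(1)$. The exponential tail of the overshoot controls the errors.

Thus \eqref{eq:I} and \eqref{eq:flux} give
\begin{equation}\label{eq:Ival}
\mathcal I_A=2\gamma\ep\Big((\ell-A+\E^*z)+(-L-s)+\frac{\E\mathsf H_-^2}{2\E\mathsf H_-}+o(1)\Big).
\end{equation}

\paragraph{Conclusion.}
When \eqref{eq:Jlog} and \eqref{eq:Ival} are added, $A$ and $\E^*z$ cancel. Since $-L-s=2\ell-\log(\pi^2I/2)$, the sum is $2\gamma\ep(3\ell+c_*+o_A(1))$. By \eqref{eq:decomp}, \eqref{eq:logU} and \eqref{eq:J}, this identifies $d_N$.

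Finally, $|\chi(x)-\chi(x')|\le C(|x|+|x'|)|x-x'|$. Both $\Delta$ and $\Psi_0(Y)$ are $O(\ell)$ on $\Omega$. Also $\E\Psi_0(Y)^2=O(\ep)$ by \eqref{eq:J} and \eqref{eq:Jchi}, and $\E|\Delta|=o(1/\ell)$ by part (a). Hence \eqref{eq:decomp} and \eqref{eq:logU} give $\E\chi(\Delta)=\E\chi(\Psi_0(Y))+o(\ep)$. Equations \eqref{eq:J} and \eqref{eq:Jchi} finish the proof.\qed

\appendix
\section{Preliminaries on random walks and moment formulae}

\subsection{Random walk in an interval}

By (H2), $\E_0e^{\theta S_1}<\infty$ for $|\theta|\le\delta$. Let $\tau_a=\inf\{k\ge0:S_k>a\}$. We use the following standard facts for both $S$ and $-S$.
\begin{itemize}
\item[(S1)] We have $\sup q^{*k}\le C/\sqrt k$. The $L^1$ distance between $q^{*k}$ and the centred Gaussian density of variance $\sigma^2k$ is at most $C/\sqrt k$ \cite{Pe,SM}.
\item[(S2)] For each $p$, there is a coupling with a Brownian motion $\mathsf B$ of variance $\sigma^2$ such that $\sup_{t\le L^3}|S_{\lfloor t\rfloor}-\mathsf B_t|\le C_p\ell$ with probability at least $1-L^{-p}$ \cite{KMT}. Also $\P_0(\max_{j\le k}|S_j|>r)\le2e^{-cr^2/k}$ for $0\le r\le k$.
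\item[(S3)] For $x\le a$ we have $\P_x(\tau_a>k)\le C(1+a-x)/\sqrt k$ \cite{Ko}, and $\E_x\sum_{k<\tau_a}e^{\delta(S_k-a)}\le C$ \cite[Lemma B.2]{Ai}.
\end{itemize}
Decomposing according to the last step before $\tau_a$ gives, for $x\le a$ and $n\le\infty$,
\begin{equation}\label{eq:over}
\P_x(\tau_a<n,\ S_{\tau_a}-a>z)\le Ce^{-\delta z}\,\E_x\sum_{k<\tau_a\wedge n}e^{\delta(S_k-a)}\le C'e^{-\delta z}.
\end{equation}
The same holds for the exit from an interval. Optional stopping then gives
\begin{equation}\label{eq:harm}
\E_x[(a-S_k)^+;\ \tau_a\ge k]\le a-x+C .
\end{equation}

\begin{lemma}\label{le:kernel}
The following estimates are uniform in the starting point $x\in\R$. In (b) and (c), $J$ is an interval whose endpoints are within $O(\ell)$ of $-L$ and $0$.
\begin{itemize}
\item[(a)] For $L\le k\le\ell L^2$, the maximum or the minimum of $S_0,\ldots,S_{k-1}$ lies in a given interval of length $O(\ell)$ with probability $O(\ell/\sqrt k)$.
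\item[(b)] $Q^J_mh(x)=\lambda_mh(x)+O(\ell/\sqrt m)$.
\item[(c)] For $m\le n\le\ell L^2$ we have $\|Q_n^J(x,\cdot)-K_n(x,\cdot)\|\le CL^{-1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Use the coupling in (S2). The extremes of $\mathsf B$ on $[0,k]$ have densities bounded by $C/\sqrt k$, which gives (a). For the same reason, the survival events defining $Q_n^J$ and $K_n$ differ by an event of probability $O(\ell/\sqrt n)$. Since $h$ is $\pi/L$-Lipschitz, (b) follows.

For (c), remove the killing during the last $r=\lfloor n^{2/3}\rfloor$ units of time. A Brownian hitting time has density at most $C/t$ at $t$, so this changes $K_n$ by $O(r/n)$. By the comparison just made, it changes $Q_n^J$ by $O(r/n+\ell/\sqrt n)$.

Now use the coupling only up to time $n-r$. When the two positions at that time are within $C\ell$, (S1) shows that the conditional laws of the endpoints are within $O(\ell/\sqrt r)$ in total variation. The total error is $O(\ell n^{-1/3})$.
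\end{proof}

\subsection{A variance bound}

Consider the free branching random walk up to a finite horizon, with particles stopped according to their time and position. Particles which reproduce are called \emph{active}, and these include the initial ones. Let $\Sigma$ be a sum of nonnegative values attached to the stopped and terminal particles, each depending on time and position. Let $f_k(x)$ be the mean contribution to $\Sigma$ of a particle born at $x$ in generation $k$, together with its descendants.

\begin{lemma}\label{le:var}
If $f_k(x)\le\Lambda e^{(1+\delta)x/2}$ for all $k\ge1$ and all $x$, then
\[
\Var\Sigma\le C\Lambda^2\,\E\sum_{v\text{ active}}e^{(1+\delta)X(v)} .
\]
\end{lemma}

\begin{proof}
Reveal the generations one at a time. The $k$-th increment of the Doob martingale of $\Sigma$ is a sum of conditionally independent centred terms, one for each active $v$ of generation $k-1$. By (H2), the conditional variance of that term is at most
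\[
\E\Big(\sum_if_k(X(v)+\xi_i)\Big)^2\le C\Lambda^2e^{(1+\delta)X(v)},
\]
where the expectation is over the displacements only. Summing over $v$ and $k$ proves the lemma.
\end{proof}

\end{document}
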